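\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem*{result}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\re}{Re}
\begin{document}
\title[Antiselfdual Hermitian metrics in class VII]{Antiselfdual Hermitian
metrics\\ on minimal surfaces of class VII}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We ask which minimal non-K\"ahler complex surfaces carry antiselfdual
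Hermitian metrics. We prove that all Enoki surfaces do, and that so does an
open set of intermediate Kato surfaces of every type. We also find an
obstruction, in the form of a sharp lower bound for the area of a curve of
arithmetic genus one, and deduce that some Kato surfaces carry no such metric.
For intermediate surfaces with one branch, these results determine exactly
when the configuration of curves guarantees existence. In the remaining
families with one branch, existence depends on the continuous moduli.
\end{abstract}
\maketitle

\section{Introduction}

A half conformally flat $4$-manifold has many local orthogonal complex
structures, but it rarely has a global one. Calderbank and Pedersen~\cite{CP}
described the local geometry of such structures in terms of K\"ahler-Weyl
connections and, in the presence of a symmetry, in terms of monopoles and
geodesic congruences. They left compactness questions aside. The most basic of
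these asks which compact complex surfaces admit a Hermitian metric that is
antiselfdual for the complex orientation. Boyer~\cite{Boyer} divided the
problem in two. If $b_1$ is even, the metric is conformal to a scalar-flat
K\"ahler metric, and there is a substantial existence theory (see, for
instance,~\cite{KLP,RS}). If $b_1$ is odd, the surface belongs to class~VII,
and much less is known.

This paper concerns the minimal surfaces of class~VII. When $b_2=0$ the metric
must be conformally flat, and only certain Hopf surfaces
occur~\cite{Pontecorvo}. When $b_2>0$, the global spherical shell conjecture,
of which a proof has been announced in~\cite{OpenAI}, says that the surface is
a \emph{Kato surface}. We work with Kato surfaces and make no use of the
conjecture. They come in three kinds: the Enoki surfaces, which are the generic
ones; the Inoue-Hirzebruch surfaces, of which there are countably many; and the
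intermediate surfaces, whose curves form a cycle with one or more branches
attached.

LeBrun~\cite{LeBrun2} found antiselfdual Hermitian metrics on parabolic Inoue
surfaces, which are the Enoki surfaces containing an elliptic curve. Fujiki and
Pontecorvo~\cite{FP} constructed them on all Inoue-Hirzebruch surfaces by
twistor methods. To our knowledge, no other Kato surface was known to carry
such a metric, and none was known not to. The evident necessary condition, that
the surface be locally conformally K\"ahler, always holds~\cite{Brunella2}.

Each Kato surface is determined by a contracting germ at $0\in\C^2$. For an
intermediate surface this may be written $(\lambda w^sz+P(w),w^k)$, with $P$ a
polynomial and $\lambda\in\C^\times$. Our main results are summarised as
follows.

\begin{result}
\textup{(i)} Every Enoki surface admits an antiselfdual Hermitian metric.

\textup{(ii)} Among the intermediate surfaces of any given type, those
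admitting such a metric include a nonempty open set.

\textup{(iii)} An intermediate surface with one branch and $s<k-1$ always
admits such a metric. If it has one branch and $s\geq k-1$ then, for each $P$,
it admits one when $|\lambda|$ is large, and none when $|\lambda|\leq1/k$.
\end{result}

After recalling the necessary background in section~\ref{KW}, we establish the
obstruction in section~\ref{Dirac}. A curve gives rise to a harmonic spinor of
one chirality. If its arithmetic genus is one, the index theorem produces a
harmonic spinor of the other chirality, to which a maximum principle applies.
The outcome is a lower bound for the area of the curve (Theorem~\ref{area}),
which an intermediate surface may be unable to meet (Theorem~\ref{none}).

In section~\ref{Enoki} we turn to Enoki surfaces. Each is an arbitrarily small
deformation of a parabolic Inoue surface, a fact which Brunella~\cite{Brunella1}
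used to find locally conformally K\"ahler metrics. The difficulty for us is
that the linearised scalar curvature operator is neither selfadjoint nor
surjective. We factorise it into two second order operators on hyperbolic
space, compute its kernel, and show that varying the Lee class accounts for the
cokernel.

The last two sections deal with existence on intermediate surfaces. In
section~\ref{Burns} we glue Burns metrics in a closed cycle. This is an
analytic relative of the construction in~\cite{FP}, based on the linear theory
of Arezzo and Pacard~\cite{AP}. In section~\ref{Inter} we determine lengths for
the necks which produce a \emph{prescribed} surface. The condition for these
lengths to be positive is, for one branch, exactly complementary to the
hypothesis of the obstruction.

The classification is not complete. We do not locate the transition between the
two behaviours in~(iii), and for surfaces with several branches there is a gap
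between the hypotheses of Theorems~\ref{none} and~\ref{exist}(i).

\section{K\"ahler-Weyl geometry and Kato surfaces}\label{KW}

We use the complex orientation throughout, which is opposite to that
of~\cite{CP}. A conformal Hermitian structure is antiselfdual if and only if
its K\"ahler-Weyl connection has zero scalar curvature and antiselfdual Faraday
form~\cite[\S2]{CP}. On a compact surface an exact antiselfdual form vanishes,
and one recovers Boyer's result that the structure is locally conformal to a
scalar-flat K\"ahler metric.

Suppose that $\pi_1(S)=\Z$, and let $\gamma$ generate the deck group of the
universal cover $\tilde S$. An antiselfdual Hermitian structure on $S$ then
amounts to a scalar-flat K\"ahler form $\omega$ on $\tilde S$ with
$\gamma^*\omega=c\,\omega$. We call $c>0$ the \emph{multiplier}. It records the
Lee class, and $c\neq1$ since $S$ is not K\"ahler. We write
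$\Box=g^{a\bar b}\partial_a\partial_{\bar b}$ and
$\scal=g^{a\bar b}R_{a\bar b}$. The derivative of $\scal$ in the direction
$\ddb\varphi$ is $-\cL\varphi$, where
\[
\cL\varphi=\Box^2\varphi+R^{a\bar b}\varphi_{a\bar b}.
\]

We next recall Kato's construction~\cite{Kato,Dloussky}. Let $B$ be a ball
about $0\in\C^2$ and let $\Pi\colon\hat B\to B$ be a sequence of $n\geq1$
blow-ups, the first at $0$ and each of the others at a point of the preceding
exceptional curve. Let $\sigma\colon\overline B\to\hat B$ be a holomorphic
embedding with $\sigma(0)$ on the last exceptional curve. Identifying the two
boundary spheres of $\hat B\smallsetminus\sigma(B)$ gives a Kato surface $S$.
It is minimal, with $\pi_1=\Z$, $b_2=n$ and $\chi(\cO)=0$. The exceptional
curves give $n$ rational curves in $S$, some of which form a cycle.

Up to isomorphism, $S$ depends only on the conjugacy class of the germ
$F=\Pi\circ\sigma$~\cite{Dloussky}. The part of $\tilde S$ inside a lift of
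$\partial B$ maps to $B$, biholomorphically over $B\smallsetminus0$, and we
choose $\gamma$ to correspond to $F$. Thus any function or form on $B$ which
$F^*$ multiplies by a constant extends to $\tilde S$.

The normal forms we need are due to Enoki and Favre~\cite{Enoki,Favre,OT}. The
Enoki surfaces are given by the germs
\begin{equation}\label{enoki}
F(z,w)=(w^nz+Q(w),\,tw),\qquad0<|t|<1,
\end{equation}
where $Q$ is a polynomial with $Q(0)=0$. The case $Q=0$ is the parabolic Inoue
surface. The intermediate surfaces are given by
\begin{equation}\label{favre}
F(z,w)=(\lambda w^sz+P(w),\,w^k),\qquad\lambda\neq0.
\end{equation}
Here $P$ is a polynomial with lowest term $w^j$, where $0<j<k$ and $j\leq s$,
and $k$ has no factor in common with all the exponents $\leq s$ occurring
in~$P$.

Call~\eqref{favre} \emph{simple} if $\gcd(j,k)=1$. Following Oeljeklaus and
Toma~\cite{OT}, we factorise the general germ into simple ones. If
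$d=\gcd(j,k)>1$, let $m$ be the first exponent in $P$ not divisible by $d$, put
$s_1=\lfloor m/d\rfloor$, and write $P(w)=P_1(w^d)+w^{ds_1}P_2(w)$, with $P_1$
accounting for the terms below $w^m$. Then $F$ is the composite of
$(w^{s_1}z+P_1,w^{k/d})$ and $(\lambda w^{s-ds_1}z+P_2,w^d)$. Rescaling the
intermediate coordinate $z$ and iterating, we obtain
\[
F=F_1\circ\dots\circ F_N,\qquad
F_a=(\lambda_aw^{s_a}z+P_a(w),\,w^{k_a}),
\]
with each $F_a$ simple. The number $N$ is the number of branches, and we read
$a$ modulo $N$. We call the sequence $(j_a,k_a,s_a)$ the \emph{type}, and put
$r_a=s_a-j_a$. The surfaces of a given type have the same configuration of
curves, and are parameterised by the $\lambda_a$ and the coefficients of
the~$P_a$.

To display the individual blow-ups, write $(j_a,k_a)=(j',k')+(j'',k'')$ with
nonnegative entries and $j'k''-j''k'=1$. Then
$F_a=\Pi_a\circ\Theta_a\circ\Pi_a'$, where
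\begin{equation}\label{factors}
\begin{gathered}
\Pi_a(x,y)=(x^{j'}y^{j''},x^{k'}y^{k''}),\qquad
\Pi_a'(z,w)=(w^{r_a}z,w),\\
\Theta_a(x,y)=(yU^{k''},yU^{-k'}),\qquad U=y^{-j_a}P_a(y)+\lambda_ax.
\end{gathered}
\end{equation}
The maps $\Pi_a$ and $\Pi_a'$ are composites of the standard charts $(xy,y)$
and $(x,xy)$ of a blow-up, and $\Pi_a$ has at least one factor. The map
$\Theta_a$ is a chart of a blow-up centred at the point $[1:1]$ of the
exceptional curve. In this way $F$ becomes a cycle of $n$ maps between copies
of $(\C^2,0)$. We call these copies \emph{stages}, and number them so that
stage $i+1$ maps to stage~$i$.

The stages from the source of $\Theta_a$ to the target of $\Theta_{a+1}$ form
the $a$th \emph{run}. Their coordinates are Laurent monomials in the
coordinates $(z,w)$ on the source of $F_a$. A vector $W\in\R^2$ assigns the
weight $W(z^pw^q)=pW_1+qW_2$ to each such monomial. At each stage there is a
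unique vector $v$ giving weight one to both coordinates. It is the order of
vanishing along the curve obtained by blowing up the origin of that stage. In
the $a$th run these vectors are
\begin{equation}\label{vectors}
(1-r_a,1),\ \dots,\ (1,1),\ (1,2),\ \dots,\ (j_{a+1},k_{a+1}).
\end{equation}
All have $v_2\geq1$, and all except $(1,1)$ have $v_1<v_2$.

\section{Curves of genus one and the Dirac operator}\label{Dirac}

Let $S$ be a compact complex surface with $\pi_1=\Z$ and $\chi(\cO)=0$,
carrying an antiselfdual Hermitian structure $\omega$. We say that a function
$f$ on $\tilde S$ has \emph{order} $d$ if $\gamma^*f=c^{d/2}f$. By Gauduchon's
theorem~\cite{Gauduchon} there is a positive function $u$ of order $-2$ with
$\partial\bar\partial(u\omega)=0$. Equivalently, $u$ is harmonic. On a flat
Hopf surface it is the inverse square of the radius.

\begin{lem}\label{max}
Let $f\geq0$ be continuous, of order $d$, and subharmonic where it is positive.
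If $-2<d<0$ then $f=0$. If $d=-2$ then $f$ is a constant multiple of $u$.
\end{lem}
\begin{proof}
The function $u^{-d/2}$ is superharmonic, and is harmonic only if $d=-2$. The
ratio $f/u^{-d/2}$ descends to $S$, so it has a maximum $M$. The subharmonic
function $f-Mu^{-d/2}$ attains its maximum value $0$, and therefore vanishes.
If $M>0$, this makes $u^{-d/2}$ harmonic.
\end{proof}

Let $L$ be a holomorphic line bundle on $S$ and $h_0$ a Hermitian metric on it,
with curvature form $\Gamma$. For $f\in C^\infty(S)$, the metric
$e^{-f}u^{-d}h_0$ over $\tilde S$ has curvature $\Gamma+\ddb(f+d\log u)$. Since
$u\omega$ is a Gauduchon metric, $f$ can be chosen to make this antiselfdual if
and only if
\[
d\int_Su^{-1}\,i\partial u\wedge\bar\partial u\wedge\omega
=\int_S\Gamma\wedge u\omega.
\]
We denote this value of $d$ by $\deg L$. It is the order of the norm of any
section pulled back from $S$. The degree of a curve is a fixed positive
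multiple of its area in the Gauduchon metric.

The metric induced by $\omega$ on the canonical bundle $K$ has antiselfdual
curvature, because $\scal=0$. Suppose then that $\Omega$ is a meromorphic
section of $K^p$ over $\tilde S$ with $\gamma^*\Omega=\nu\Omega$, and write its
divisor as $-pD$. The order of $|\Omega|^{-1/p}$ is $\deg D$, so
\begin{equation}\label{degK}
\deg D=2-\frac{2\log|\nu|}{p\log c}.
\end{equation}
In particular an anticanonical divisor has degree two.

\begin{thm}\label{area}
If $C$ is a nonzero effective divisor with $C\cdot(C+K)=0$, then
$\deg C\geq1$. If equality holds, the conformal structure admits a second
orthogonal complex structure $J'\neq\pm J$ inducing the same orientation.
\end{thm}
\begin{proof}
Put $d=\deg C>0$ and give $L=\cO(C)$ the metric over $\tilde S$ constructed
above. Consider the twisted Dirac operators
\[
\mathcal D^-=\partial+\partial^*\colon
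\Omega^{1,0}(L)\to\Omega^{0,0}(L)\oplus\Omega^{2,0}(L),\qquad
\mathcal D^+=(\mathcal D^-)^*.
\]
The generator $\gamma$ acts on each $\Lambda^{p,0}\otimes L$ by a homothety.
Rescale these actions to be unitary, and say that a section $\psi$ has order
$b$ if $\gamma^*\psi=c^{b/2}\psi$. Sections of a given order are the sections
of a bundle on $S$, and $\mathcal D^\pm$ lower the order by one. On any order,
$\mathcal D^-$ is an elliptic operator on $S$ whose symbol is conjugate to that
of the Dolbeault complex of $L^{-1}$. Its index is therefore
\[
-\chi(L^{-1})=-\chi(\cO)-\tfrac12C\cdot(C+K)=0.
\]

Let $e$ be the canonical section of $L$. The curvature of $L$ is orthogonal to
$\omega$, so $\partial^*\partial e=\bar\partial^*\bar\partial e=0$, and hence
$\mathcal D^-\partial e=0$. Also $\partial e\neq0$, since a parallel section
has no zeros. Thus $\mathcal D^-$ has a kernel in order $d-1$, and so it has a
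cokernel in order $d-2$. Integration against $\omega^2$ over $S$ pairs orders
whose sum is $-4$. We conclude that $\mathcal D^+\psi=0$ has a nonzero solution
of order $-2-d$.

The scalar curvature vanishes and the curvatures of $L$ and $K$ are
antiselfdual, so the Weitzenb\"ock formula gives $\nabla^*\nabla\psi=0$. A
harmonic spinor in four dimensions satisfies the refined Kato inequality
$\bigl|d|\psi|\bigr|^2\leq\frac34|\nabla\psi|^2$ (see~\cite{CGH}). Where
$\psi\neq0$ we therefore have
$|\psi|\,\Delta|\psi|\geq\frac13\bigl|d|\psi|\bigr|^2$, with $\Delta=2\Box$,
which says that $|\psi|^{2/3}$ is subharmonic. Its order is $-\frac23(2+d)$, so
Lemma~\ref{max} forces $d\geq1$.

If $d=1$ we may take $|\psi|^{2/3}=u$. For the scalar-flat metric $u^2g$, the
spinor $u^{-3/2}\psi$ is harmonic and has constant length, so it is parallel by
the Weitzenb\"ock formula. Hence $u^2g$ is K\"ahler for a $\gamma$-invariant
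complex structure $J'$, and $J'\neq\pm J$ because $u$ is not constant.
\end{proof}

In twistor terms, the passage from $\partial e$ to $\psi$ is an application of
Riemann-Roch and Serre duality, and the last step is a weighted form of
Hitchin's vanishing theorem~\cite{Hitchin}.

The bound is sharp. On a hyperbolic or parabolic Inoue surface there is an
anticanonical divisor consisting of two disjoint curves of arithmetic genus
one, and both must have degree one. It follows that \emph{every} antiselfdual
Hermitian metric on these surfaces is bihermitian, as the examples
of~\cite{FP,LeBrun2} are.

Now let $S$ be intermediate. Let $(\rho_a)$ be the periodic solution of
\[
\rho_a=(s_a+\rho_{a+1})/k_a.
\]
These numbers are positive and depend only on the type, and $\rho_1=s/(k-1)$.

\begin{thm}\label{none}
Suppose that $\rho_a\geq1$ for all $a$. Then the surface with
germ~\eqref{favre} admits no antiselfdual Hermitian metric when
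$|\lambda|\leq1/k$. The hypothesis holds if $N=1$ and $s\geq k-1$, and it holds
for any $N$ if $k-1$ divides $s$.
\end{thm}
\begin{proof}
Suppose there is such a metric. We first check that $c<1$. The function
$G=\log|w|$ extends to a negative plurisubharmonic function on $\tilde S$ with
$\gamma^*G=kG$. For $\eps>0$, $(-G)^{-\eps}$ is continuous and subharmonic, of
order $-2\eps\log k/\log c$. If $c>1$, this contradicts Lemma~\ref{max} for
small~$\eps$.

The form $\Omega=w^{-1-\rho_1}dz\wedge dw$ satisfies $F^*\Omega=k\lambda\Omega$.
More precisely, this holds for the $(k-1)$st powers, which are single valued.
Its poles define a rational divisor $D$ on $S$, supported on the rational
curves, and~\eqref{degK} gives
\[
\deg D=2+\frac{2\log|k\lambda|}{\log(1/c)}.
\]
In the $a$th run, $\Omega$ is a constant multiple of
$w^{-1-\rho_{a+1}}dz\wedge dw$. The curve with vector $v$ therefore has
multiplicity $1-v_1+\rho_{a+1}v_2$ in $D$. By~\eqref{vectors} this is at least
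two, unless $v=(1,1)$, when it is at least one.

A curve with $v=(1,1)$ arises by blowing up a point which lies only on the
curve $w=0$, and its intersection with that curve is blown up next. It thus
meets the rest of the configuration in a single point, and does not belong to
the cycle $C$. Hence $D-2C$ is effective and nonzero. Since $C\cdot(C+K)=0$,
Theorem~\ref{area} gives $\deg D>2$, that is, $|k\lambda|>1$.

Finally, if $k-1$ divides $s$, then all the $\rho_a$ are positive integers.
\end{proof}

\section{Hyperbolic monopoles and Enoki surfaces}\label{Enoki}

We begin with LeBrun's metrics~\cite{LeBrun1,LeBrun2}. In the language
of~\cite{CP}, these come from monopoles on $\cH^3$ together with the
horospherical congruence. Fix $n$ and $t$, and let $\gamma(w,q)=(tw,|t|q)$ act
on the upper half space $\{w\in\C,\ q>0\}$. Choose $n$ orbits of points $p_i$
on the axis $w=0$, and put $V=1+\sum_i(e^{2d_i}-1)^{-1}$, where $d_i$ is the
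hyperbolic distance from $p_i$. Let $\theta$ be a circle connection with
$d\theta={*dV}$, and let $T$ generate the circle action. Then
\[
g=V(|dw|^2+dq^2)+q^2V^{-1}\theta^2
\]
is scalar-flat K\"ahler, with $(1,0)$-forms $dw$ and $V\,dq/q+i\theta$. It
extends smoothly when fixed points are added over the $p_i$ and over
$\{q=0,\ w\neq0\}$. The map $\gamma$ lifts to a holomorphic homothety with
multiplier $c=|t|^2$ and compact quotient~$S_0$.

Away from the axis we may write $\theta=d\vartheta+A\,d\arg w$, where $A$
depends on $\varrho=|w|$ and $q$, with $A_\varrho=\varrho V_q/q$ and
$A_q=-\varrho V_\varrho/q$. On the axis, $A$ takes integer values and increases
by one at each $p_i$. Hence $\gamma^*A=A-n$. The equation
\[
dz/z=V\,dq/q+i\theta-A\,dw/w
\]
defines a holomorphic coordinate $z$ which vanishes on $q=0$, and $(zw^l,w)$
are coordinates near the segment of the axis on which $A=l$. After rescaling
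$w$ and $q$, we have $\gamma(z,w)=(w^nz,tw)$. So $S_0$ is the parabolic Inoue
surface.

The moment map of $T$ is $\mu=q^2/2$. The form $\Omega=dw\wedge dz/z$ has no
zeros, has a simple pole along $q=0$, and satisfies $\gamma^*\Omega=t\Omega$.
The volume form is a constant multiple of $\mu\,\Omega\wedge\overline\Omega$.
With $h=\log\mu$ we therefore have $R_{a\bar b}=-h_{a\bar b}$ and $\Box h=0$.
Let $Z$ be the $(0,1)$ part of the gradient of $h$.

\begin{lem}
$\cL=(\Box+Z)(\Box-Z)$.
\end{lem}
\begin{proof}
In a unitary frame $Zf=h_af_{\bar a}$. Since $\mu$ is a Killing potential,
$h_{ab}=-h_ah_b$, and hence $h_{ab\bar b}=-h_{a\bar b}h_b$. It follows that
\[
\Box Zf=Z\Box f+h_{a\bar b}f_{\bar ab}
-h_bh_{a\bar b}f_{\bar a}-h_ah_bf_{\bar a\bar b}
=Z\Box f-R_{a\bar b}f_{\bar ab}-Z^2f.\qedhere
\]
\end{proof}

Write $w=x+iy$, and let $D$ denote horizontal differentiation. On functions of
weight $m$, meaning that $Tf=imf$, we have $Z=(qV)^{-1}(D_q-mV/q)$ and
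\begin{equation}\label{ops}
2V(\Box\pm Z)=D_x^2+D_y^2+D_q^2+\frac{1\pm2}qD_q-\frac{m^2V^2\pm2mV}{q^2}.
\end{equation}
If $m\geq0$, a smooth function of weight $m$ has the form $z^mf(|z|^2,w)$ near
$q=0$, so $Z$ preserves smoothness. If $m=0$, then $2V(\Box+Z)$ is the
Laplacian of $\R^6=\C\times\R^4$, with $q$ as the radius in $\R^4$. The subsets
of $\R^6$ corresponding to the fixed points have codimension at least three, so
they are removable for locally bounded subharmonic functions.

Let $\cV$ be the space of real functions $\Phi$ on $\tilde S_0$ such that
$\gamma^*\Phi-c\Phi=\re(bw^2)$ for some $b\in\C$. The functions of order two
have codimension two in $\cV$, and on them $\cL$ has index zero. Thus $\cL$
maps $\cV$ to the functions of order $-2$ with index two.

\begin{prop}\label{kernel}
The kernel of $\cL$ on $\cV$ is spanned by $q^2$ and the real and imaginary
parts of $w^2$. Consequently the cokernel has dimension one.
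\end{prop}
\begin{proof}
As $\cL$ is real and commutes with $T$, it suffices to consider a solution
$\Phi$ of weight $m\geq0$. The smooth function $f=(\Box-Z)\Phi$ is
$\gamma$-invariant and satisfies $(\Box+Z)f=0$. Put $R^2=\varrho^2+q^2$.

Suppose first that $m\geq1$. Then $f$ vanishes at the fixed points, and
by~\eqref{ops} $|f|$ has no positive maximum elsewhere. So $f=0$. Moreover
$\Phi$ has order two and $|\Phi|\leq CqR$. Let $\phi(\varrho,q)$ be the
coefficient of $e^{im\vartheta+il\arg w}$ in $\Phi/q$. The equation
$(\Box-Z)\Phi=0$ becomes
\[
\phi_{\varrho\varrho}+\frac{\phi_\varrho}\varrho+\phi_{qq}+\frac{\phi_q}q
=\Bigl(\frac{(l-mA)^2}{\varrho^2}+\frac{(mV-1)^2}{q^2}\Bigr)\phi.
\]
The left hand side is the Laplacian of $\R^4=\R^2\times\R^2$. The two
coordinate planes are removable, so $|\phi|$ is subharmonic on $\R^4$. Now
$A\to\infty$ as $R\to\infty$, so $\Delta|\phi|\geq8|\phi|/R^2$ for large $R$.
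The corresponding equation has solutions $R^2$ and $R^{-4}$. Since
$|\phi|\leq CR$, comparison gives $|\phi|\leq\eps R^2+C'R^{-4}$ for every
$\eps>0$. Thus $|\phi|$ tends to zero at infinity, and so it vanishes. Hence
$\Phi=0$.

Suppose now that $m=0$. Then $f$ is bounded and harmonic on $\R^6$, so it is a
constant $2\kappa$, and
\[
\Phi_{xx}+\Phi_{yy}+\Phi_{qq}-\Phi_q/q=4\kappa V.
\]
Letting $q\to0$, we see that $\Phi(w,0)-\kappa|w|^2$ is harmonic on
$\C^\times$. It is bounded by a multiple of $|w|^2(1+\bigl|\log|w|\bigr|)$, so
it has the form $\re(b_0w^2)$. Subtracting this term, we may write
$\Phi=\kappa|w|^2+q^2\Psi$. Restriction to $q=0$ shows that now $b=0$, so
$\Psi$ is $\gamma$-invariant. It is also continuous, and on $\R^6$ it satisfies
$\Delta\Psi=4\kappa(V-1)/q^2$. The right hand side does not change sign, while
$\Psi$ attains both its maximum and its minimum. Therefore $\Psi$ is constant
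and $\kappa=0$.
\end{proof}

The missing direction comes from the multiplier.

\begin{prop}\label{lee}
Consider a smooth family of circle invariant K\"ahler forms on $\tilde S_0$,
passing through $\omega$, on each of which $\gamma$ acts by a multiplier. If
the first variation of $\scal$ vanishes, so does that of the multiplier.
\end{prop}
\begin{proof}
Let $\omega'$ be a member of the family close to $\omega$, with multiplier $c'$
and with moment map $\mu'$ vanishing on $z=0$. Define a smooth invariant
function $f$ by $\omega'^2=e^f\mu'\,\Omega\wedge\overline\Omega$. Then
$\gamma^*f=f+\log(c'/|t|^2)$. The $(1,0)$ gradient $\Xi$ of $\mu'$ preserves
$\Omega\wedge\overline\Omega$, so its divergence is
$\Box'\mu'=\Xi(f+\log\mu')$. This gives $\Box'\log\mu'=Z'f$, and hence
\[
\scal'=-\Box'(f+\log\mu')=-(\Box'+Z')f.
\]
At $\omega$, $f$ is constant, so its variation satisfies $(\Box+Z)\dot f=0$.
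Thus $\dot f$ is harmonic on $\R^6\smallsetminus0$, with at most logarithmic
growth at both ends. It is therefore constant, and $\dot c=0$.
\end{proof}

\begin{thm}\label{enokithm}
Every Enoki surface admits an antiselfdual Hermitian metric.
\end{thm}
\begin{proof}
Let $(\Pi,\sigma)$ be Kato data for $S_0$ over a small ball $B$ in the
coordinates $(z,w)$. Put $\alpha_\eps(z,w)=(z+\eps Q(w/t),w)$, and let $S_\eps$
be the surface with data $(\Pi,\sigma\circ\alpha_\eps)$. Its germ is conjugate
to $(w^nz+\eps Q(w),tw)$. Rescaling $z$ shows that $S_\eps$ is the
surface~\eqref{enoki} for every small $\eps\neq0$.

The form $\omega$ on $B\smallsetminus0$ extends over the origin as a closed
positive current~\cite{Harvey}. It therefore has a smooth circle invariant
potential $f_0$ on a collar of $\partial B$. Let $\chi$ be an invariant cutoff
function in the collar, equal to one near $\partial B$. Modify $\omega$ on the
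fundamental domain by replacing $f_0$ with
\[
(1-\chi)f_0+\chi\bigl((c/c')\,\alpha_\eps^*f_0+\re(bw^2)\bigr).
\]
For $(\eps,c',b)$ near $(0,c,0)$, this defines a K\"ahler form on
$\tilde S_\eps$ with multiplier $c'$. We add to it $\ddb\varphi$, where
$\gamma^*\varphi=c'\varphi$.

After smoothly trivialising the family of surfaces and the flat line bundles
involved, the scalar curvature becomes a smooth function of
$(\eps,c',b,\varphi)$, with $\varphi$ in $C^{4,\alpha}$ and values in
$C^{0,\alpha}$. At the base point, the variations of $(b,\varphi)$ are exactly
the forms $\ddb\Phi$ with $\Phi\in\cV$. Their image has codimension one by
Proposition~\ref{kernel}. If the derivative with respect to $c'$ were
$\cL\Phi$, we could average $\Phi$ over the circle and contradict
Proposition~\ref{lee}. So the derivative with respect to $(c',b,\varphi)$ is
surjective. The implicit function theorem gives a scalar-flat solution for all
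small $\eps$, and it is smooth by elliptic regularity.
\end{proof}

\section{Cycles of Burns metrics}\label{Burns}

Let $\pi\colon X\to\C^2$ be the blow-up of the origin. In this section $z$
denotes a point of $\C^2$. The Burns metric $\omega_0=\ddb(|z|^2+\log|z|^2)$ on
$X$ is scalar-flat and asymptotically Euclidean. Let $o$ be the origin of the
chart $z=(\xi_1\xi_2,\xi_2)$. At $o$, $\omega_0$ is the standard Hermitian form
in the coordinates $\xi$.

We shall join $n$ copies of $X$ in a cycle, attaching the end of each to the
point $o$ of its predecessor. Correcting the scalar curvature changes the
metric at $o$, and the attaching maps must respond to this change. We allow
them to do so according to any continuous rule.

Let $\varrho$ be a positive function on $X\smallsetminus o$, equal to $|\xi|$
near $o$ and to $|z|$ near infinity, and put
$\delta=\min(\varrho,\varrho^{-1})^{1/2}$. Estimates written with $O(\cdot)$
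refer to scale invariant H\"older norms on balls of radius comparable to
$\varrho$. These are $C^{4,\alpha}$ norms for potentials and $C^{0,\alpha}$
norms for curvatures. Let $\|f\|$ be the norm on the space of functions with
$f=O(\varrho^{-2}\delta)$.

\begin{lem}\label{inverse}
There is a linear operator $G$ on this space such that $\cL Gf=f$, with
$Gf=O(\|f\|\varrho^{3/2})$ away from $o$. Near $o$, $Gf$ is the sum of a
polynomial of degree at most two, with coefficients $O(\|f\|)$, and a term
$O(\|f\|\varrho^{5/2})$. If a bounded sequence $f_\nu$ converges locally
uniformly to $f$, then $Gf_\nu\to Gf$ in $C^2_{\mathrm{loc}}(X)$ and in
$C^4_{\mathrm{loc}}(X\smallsetminus o)$.
\end{lem}
\begin{proof}
The indicial roots of the flat bilaplacian are integers. By perturbation from
the flat case, we can therefore solve $\cL\varphi=f$ on a small punctured ball
about $o$ with $\varphi=O(\|f\|\varrho^{5/2})$. Cutting off this solution
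reduces us to the case that $f$ vanishes near $o$.

On $X$, the operator $\cL$ from weight $3/2$ to weight $-5/2$ is Fredholm, and
its cokernel is dual to its kernel in weight $-3/2$. As in~\cite{AP},
integration by parts shows that an element of this kernel is the potential of a
decaying holomorphic vector field, and so it vanishes. This proves existence.

A solution with the stated bounds is unique up to the finite dimensional kernel
of $\cL$ in weight $3/2$. We choose the solution which is $L^2$ orthogonal to
this kernel over a fixed large compact set. The last assertion then follows
from uniqueness and the Arzel\`a-Ascoli theorem.
\end{proof}

\begin{prop}\label{glue}
Let $n\geq2$, let $\cN$ be a neighbourhood of $\omega_0|_o$ among Hermitian
forms on $T_oX$, and let $\mathcal F$ be a compact family of holomorphic
embeddings of a fixed ball into $X$, each sending $0$ to $o$. Then there is
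$\eps_*>0$ with the following property. For $i\in\Z/n$, let
\[
\eps_i\colon\cN^n\to(0,\eps_*),\qquad\phi_i\colon\cN^n\to\mathcal F
\]
be continuous maps such that, for each $h=(h_i)$, the derivative of $\phi_i(h)$
at $0$ is an isometry from $\C^2$ to $(T_oX,h_i)$. Then for some $h$, the Kato
surface with germ
\[
(\pi\circ\phi_1\circ\eps_1)\circ\dots\circ(\pi\circ\phi_n\circ\eps_n)
\]
admits an antiselfdual Hermitian metric.
\end{prop}
\begin{proof}
We use overlapping cutoffs, as in the gluing of instantons~\cite{DK}. Let
$\eta>0$ be small, and take functions $f_i$ on copies $X_i$ of $X$, with
$\|f_i\|\leq\eta$. Put $\omega_i=\omega_0+\ddb Gf_i$ and $h_i=\omega_i|_o$.
These forms determine $\eps_i$ and $\phi_i$.

Use $x=\phi_i^{-1}$ as a coordinate near $o\in X_i$, and write $\eps=\eps_i$.
Join $X_i$ to $X_{i+1}$ by setting $x=\eps z$ on the neck
$\eps^{2/3}\leq|x|\leq\eps^{1/3}$, discarding the part of $X_i$ inside the neck
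and the part of $X_{i+1}$ outside it. Doing this for all $i$ produces the Kato
surface in the statement. By the isometry condition, on the neck we have
\[
\omega_i=\ddb(|x|^2+a+\varphi'),\qquad
\eps^2\omega_{i+1}=\ddb(|x|^2+\eps^2\log|x|^2+\varphi'').
\]
Here $a=O(|x|^3)$ comes from $\omega_0$, the term $\varphi'=O(\eta|x|^{5/2})$
is $Gf_i$ minus its quadratic Taylor polynomial in $x$, and
$\varphi''=\eps^2Gf_{i+1}=O(\eta\eps^{1/2}|x|^{3/2})$.

Let $\chi'$ vanish near the inner end of the neck and equal one for
$|x|\geq2\eps^{2/3}$. Let $\chi''$ vanish near the outer end and equal one for
$|x|\leq\frac12\eps^{1/3}$. The potential
\[
|x|^2+\chi'(a+\varphi')+\chi''(\eps^2\log|x|^2+\varphi'')
\]
interpolates between the two forms. We obtain a K\"ahler form on the universal
cover, with multiplier $\prod\eps_i^2$.

Let $\chi_i$ be the function on $X_i$ given by $\chi'$ and $\chi''$ on its two
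necks and by one between them, and set
\[
E=\scal+\textstyle\sum_i\chi_if_i.
\]
In this formula the $f_i$ are rescaled across the necks in the same way as the
scalar curvature, so that $\varrho^2E$ is scale invariant. On a neck we take
$\varrho=|x|$ and $\delta=\max(|x|,\eps/|x|)^{1/2}$. We claim that
\begin{equation}\label{error}
\varrho^2E=O\bigl((\eta^2+\eps_*^{1/6})\,\delta\bigr),
\end{equation}
with a constant independent of $\eta$, $\eps_*$ and the $f_i$.

Away from the necks, $E$ is the nonlinear part of $\scal(\omega_i)$. Its terms
are at least quadratic in $\ddb Gf_i$ and involve at most two derivatives of
this form in total. They are $O(\eta^2\varrho^{-3/2})$ near $o$ and
$O(\eta^2\varrho^{-3})$ elsewhere, as required.

On a neck, $\delta\leq\eps^{1/6}$, so any contribution $O(\delta^2)$ to
$\varrho^2E$ is admissible. Expand about the flat metric in $x$, with Laplacian
$\Box_0$. The nonlinear terms contribute $O(\delta^2)$, and so do $a$ and
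$\eps^2\log|x|^2$. So too do the terms involving derivatives of the cutoffs:
where $d\chi'\neq0$ we have $|x|^{1/2}=O(\delta^2)$, and where $d\chi''\neq0$
we have $(\eps/|x|)^{1/2}=O(\delta^2)$. There remain
\[
\chi'(f_i-\Box_0^2\varphi')\qquad\text{and}\qquad
\chi''(\eps^{-2}f_{i+1}-\Box_0^2\varphi'').
\]
The Burns metrics of $X_i$ and $X_{i+1}$ differ from the flat metric by
$O(\eta+|x|)$ and $O(\eps^2/|x|^2)$ respectively, and $\cL$ applied to the
Taylor polynomial is $O(\eta)$. These two terms therefore contribute
$O(\eta^2\delta+\delta^2)$, and~\eqref{error} follows.

Choose a partition of unity $(\beta_i)$ which passes from $\beta_{i+1}$ to
$\beta_i$ in the region $\eps^{1/2}\leq|x|\leq2\eps^{1/2}$. Then
$\chi_i\beta_i=\beta_i$, and on the support of $\beta_i$ the weight $\delta$ is
comparable to that of $X_i$. Hence $\|\beta_iE\|\leq C(\eta^2+\eps_*^{1/6})$.
This is at most $\eta$ if we choose first $\eta$ and then $\eps_*$ small.

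The map $(f_i)\mapsto(\beta_iE)$ thus preserves the convex set
$\{\|f_i\|\leq\eta\}$. For the topology of locally uniform convergence this set
is compact, and the map is continuous by Lemma~\ref{inverse}. The
Schauder-Tychonoff theorem provides a fixed point. There $\sum\chi_if_i=E$, so
$\scal=0$, and the metric is smooth by elliptic regularity.
\end{proof}

\section{Intermediate surfaces}\label{Inter}

It remains to find a rule in Proposition~\ref{glue} for which the resulting
surface does not depend on $h$. We do this by making a linear change of
coordinates at each stage of~\eqref{factors}, which leaves the conjugacy class
of the germ unchanged. Within a run, the problem reduces to two linear
equations for the lengths of the necks.

\begin{prop}\label{close}
Fix a type. Let $\tau_a>0$ and $\Lambda_a\in\R$ be such that, for each $a$, the
vector
\[
Y_a=(j_{a+1}\tau_{a+1}+r_a\tau_a-\Lambda_a,\ \ k_{a+1}\tau_{a+1}-\tau_a)
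\]
lies in the open cone spanned by $(1,1)$ and $(j_{a+1},k_{a+1})$. Let $M>0$.
Then for all sufficiently large $T$, a surface of this type admits an
antiselfdual Hermitian metric provided that
$\bigl|\log|\lambda_a|-\Lambda_aT\bigr|\leq M$ and the degrees and coefficients
of the $P_a$ are bounded by $M$.
\end{prop}
\begin{proof}
Write the map from stage $i+1$ to stage $i$ as $\pi\circ\sigma_i$, where
$\sigma_i$ is a chart of $X$. A linear automorphism $A$ of $\C^2$ has a lift
$\hat A$ to $X$. Fix a unitary matrix $R_i$ with $\hat R_i\sigma_i(0)=o$,
taking the identity or the interchange of coordinates when $\sigma_i$ is a
standard chart. Any Hermitian inner product $g_i$ at stage $i$ is uniquely of
the form $|A_i\cdot|^2$, where $A_iR_i^{-1}$ is lower triangular with positive
diagonal. The lift of such a triangular matrix fixes $o$, and its derivative
there is positive diagonal.

Given $h\in\cN^n$, with $\cN$ small, we seek $g_i$ and $\eps_i=e^{-\ell_i}$
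such that
\begin{equation}\label{recur}
g_{i+1}=\eps_i^{-2}\,\bigl(d(\hat A_i\sigma_i)_0\bigr)^*h_i
\qquad\text{for all }i\in\Z/n.
\end{equation}
The maps $\phi_i=\hat A_i\circ\sigma_i\circ A_{i+1}^{-1}\circ\eps_i^{-1}$ then
satisfy the isometry condition of Proposition~\ref{glue}. Furthermore
$\pi\phi_i\eps_i=A_i(\pi\sigma_i)A_{i+1}^{-1}$, so the resulting germ is
conjugate to $F$.

At a stage with coordinates $(x,y)$, a weight vector $W$ defines a diagonal
matrix $e^W$ with entries $e^{W(x)}$ and $e^{W(y)}$. We describe $g_i$ by a
pair $(W_i,\kappa_i)$, writing it as the pullback by $e^{W_i}$ of
$|x|^2+|y|^2+2\re(\kappa_ix\bar y)$. Let $v_i$ be the vector of stage $i$
in~\eqref{vectors}.

Suppose that $\sigma_i$ is a standard chart. It intertwines the matrices $e^W$
at its two stages. Hence~\eqref{recur} says that $\kappa_{i+1}$ is the
normalised off-diagonal entry of $h_i$ or its conjugate, and that
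\begin{equation}\label{step1}
W_{i+1}=W_i+\ell_iv_{i+1}+e_i,
\end{equation}
where $e_i$ is a continuous function of $(\kappa_i,h_i)$ alone. As long as
$|\kappa_i|\leq\frac12$, the vector $e_i$ is bounded, and $\phi_i$ is
$\sigma_i$ composed on each side with a matrix from a fixed compact subset of
$\mathrm{GL}(2,\C)$.

Suppose instead that $\pi\sigma_i=\Theta_a$, so that stage $i$ ends a run. Here
we \emph{prescribe} $g_i$. We take $W_i=\tau_aT(j_a,k_a)$, so that $e^{W_i}$ is
the scalar $e^{\tau_aT}$. The preceding chart is a standard one, and we take
$\kappa_i$ to be the value it dictates, which depends only on $h_{i-1}$. In the
coordinates $\tilde x=\lambda_ax$ and $\tilde y=e^{\tau_aT}y$ at stage $i+1$,
\[
e^{\tau_aT}\Theta_a=(\tilde yU^{k''},\tilde yU^{-k'}),\qquad
U=1+\tilde x+O(e^{-\tau_aT}\tilde y).
\]
For large $T$, therefore, $\hat A_i\sigma_i$ lies in a fixed compact family of
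embeddings of a fixed ball in these coordinates, and its derivative at the
origin is nearly diagonal. Equation~\eqref{recur} now gives
$|\kappa_{i+1}|\leq\frac12$, and again $\phi_i$ lies in a fixed compact family.
Since $(x,y)=(w^{r_a}z,w)$, it also gives
\begin{equation}\label{step2}
W_{i+1}=(\log|\lambda_a|-r_a\tau_aT,\ \tau_aT)+\ell_iv_{i+1}+e_i,
\end{equation}
where $e_i$ is continuous in $h$, independent of the neck lengths, and bounded
uniformly in $T$.

Starting from each prescribed inner product, we use~\eqref{step2}
and~\eqref{step1} to pass along the following run. We have a solution
of~\eqref{recur} exactly when we arrive at the next prescribed weight, that is,
when
\[
\sum\ell_iv_{i+1}=TY_a+B_a(h)\qquad\text{for each }a.
\]
The sum is over the stages $i+1$ in the $a$th run, and $B_a$ is continuous and
uniformly bounded. Different runs involve different $\ell_i$.

The vectors $(1,1)$ and $(j_{a+1},k_{a+1})$ both occur in the sum, and $Y_a$
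lies in the open cone they span. Hence $Y_a=\sum b_iv_{i+1}$ with every
$b_i>0$. Put $\ell_i=b_iT$, and then adjust the coefficients of these two
vectors to absorb $B_a(h)$. The resulting $\eps_i$ and $\phi_i$ are continuous
in $h$, and the $\eps_i$ tend to zero uniformly as $T\to\infty$.
Proposition~\ref{glue} applies.
\end{proof}

\begin{thm}\label{exist}
\textup{(i)} If $\prod_a(k_a-j_a)>\prod_a(s_a-j_a+1)$, then every intermediate
surface of type $(j_a,k_a,s_a)$ admits an antiselfdual Hermitian metric.

\textup{(ii)} For any type, such metrics exist for a nonempty open set of the
parameters $(\lambda_a,P_a)$.

\textup{(iii)} If $N=1$ then, for each $P$, they exist whenever $|\lambda|$ is
sufficiently large.
\end{thm}
\begin{proof}
The hypothesis of (i) allows us to choose $\tau_a>0$ with
$(k_{a+1}-j_{a+1})\tau_{a+1}>(r_a+1)\tau_a$ for all $a$. Take $\Lambda_a=0$.
The entries of $Y_a$ are then positive, and their ratio lies strictly between
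$j_{a+1}/k_{a+1}$ and one. So Proposition~\ref{close} applies to any fixed
surface.

For an arbitrary type, take $\tau_a=1$, and let $\Lambda_a>0$ be slightly less
than $r_a+j_{a+1}/k_{a+1}$. The ratio of the entries of $Y_a$ is then slightly
greater than $j_{a+1}/k_{a+1}$. This proves (ii), and (iii) follows on setting
$T=\Lambda_1^{-1}\log|\lambda|$.
\end{proof}

When $N=1$, the inequality in (i) reads $s<k-1$. The theorem in the
introduction therefore follows from Theorems~\ref{none}, \ref{enokithm}
and~\ref{exist}.

The simplest examples already show both kinds of behaviour. The germ
$(\lambda wz+w,w^k)$ defines an intermediate surface with $b_2=k$. For
$k\geq3$, this surface carries an antiselfdual Hermitian metric for every
$\lambda\neq0$. For $k=2$, it carries one when $|\lambda|$ is large and none
when $|\lambda|\leq\frac12$, although all of these surfaces are locally
conformally K\"ahler and have the same configuration of curves.

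\end{document}
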